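\documentclass[10pt, twoside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\tS}{\widetilde S}
\newcommand{\bC}{\overline C}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\md}{md}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{intromain}{Theorem \ref{ThmMain}}
\newtheorem*{introcor}{Corollary \ref{CorPlane}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
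\numberwithin{equation}{section}

\begin{document}

\title{Cuspidal Models of Curves in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every smooth projective curve is birational to a plane curve with only nodes. This paper treats the question whether cusps can be used instead, that is, whether every curve admits an injective morphism to $\PP^2$. We show that the answer is negative over every algebraically closed field of positive characteristic, including $\overline{\F}_p$.

More precisely, the curves of genus $g$ that map injectively to a fixed smooth projective surface with $b_1=0$ lie in a closed subset of $M_g$ of dimension at most $(\frac83+o(1))g$. This proves a conjecture of Ballico and Ventura in every positive characteristic, for general and not only for very general curves. No assumption is made on the degree of the morphism or on the type of the cusps.
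\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $C$ be a smooth projective curve of genus $g$ over $k$. The curve can be embedded in $\PP^3$, and a general projection maps it birationally onto a nodal plane curve. Usually there is no embedding in $\PP^2$, but one may still ask for an injective morphism $C\to\PP^2$. The image of such a morphism is a \emph{cuspidal} curve: it has a single branch at each of its points. This leads to two questions.
\begin{enumerate}
\item[(Q1)] Does every smooth projective curve admit an injective morphism to $\PP^2$?
\item[(Q2)] If not, how large is the set of curves in the moduli space $M_g$ that do?
\end{enumerate}

Interest in cuspidal models goes back to Ferrand \cite{Fer}, who proved that in characteristic $p$ a smooth space curve with an injective linear projection to the plane is a set-theoretic complete intersection. Piene \cite{Pie} showed in characteristic zero that a general canonical curve of genus $4$ has no such projection. Her result concerns one embedding, while (Q1) allows all linear series of all degrees. In this form the question was posed by Micha\l ek, see \cite[Question 1.1]{BV}, and G\"orlach \cite{Gor} studied its analogue for complex varieties of any dimension. Ballico and Ventura constructed many injective linear series. They conjectured that over any algebraically closed field a very general curve of large genus has no separable injective morphism to $\PP^2$ \cite[Conjecture 1.2]{BV}. As far as we know, not a single curve in positive characteristic was known to give a negative answer to (Q1).

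Our main result answers (Q1) and gives a bound for (Q2). It applies to other target surfaces as well.

\begin{intromain}
Let $\Sigma$ be a smooth projective surface over $k$ with $b_1(\Sigma)=0$, and let $\varepsilon>0$. If $g$ is large in terms of $p$, $b_2(\Sigma)$ and $\varepsilon$, then the curves of genus $g$ that admit an injective morphism to $\Sigma$ lie in a closed subset of $M_g$ of dimension at most $(\frac83+\varepsilon)g$.
\end{intromain}

Since $\dim M_g=3g-3$, the conjecture of Ballico and Ventura follows in every positive characteristic.

\begin{introcor}
For every prime $p$ there is a number $g_0$ such that a general curve of genus $g\geq g_0$ over $k$ admits no injective morphism to $\PP^2$. In particular, it is not birational to a cuspidal plane curve.
\end{introcor}

Here ``general'' refers to a dense Zariski open set that does not depend on the degree. So the corollary produces curves over $\overline{\F}_p$, where a statement about very general curves would be empty. We do not make $g_0$ explicit, and we do not treat characteristic zero.

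Over $\mathbb C$, cuspidal curves are controlled by the logarithmic Bogomolov--Miyaoka--Yau inequality. For instance, Tono \cite{Ton} used it to bound the number of cusps in terms of $g$. Both statements fail in characteristic $p$: for a general polynomial $f$ of degree $d$ prime to $p$, the curve $y^p=f(x)$ is rational and cuspidal and has at least $d-1$ cusps. Moreover, cusps can move along a curve that stays fixed to first order, as in the family $y^2=x^p-a^p$ for odd $p$ (see \cite{CGL} for such phenomena).

We deal with the first difficulty by changing the surface. Injectivity is not affected by purely inseparable maps, so $\Sigma$ may be divided by a $p$-closed foliation. Dividing repeatedly by foliations that destabilize a logarithmic cotangent bundle, we arrive at a surface that has few moduli compared with $g$. This use of unstable cotangent bundles goes back to Ekedahl \cite{Eke} and Shepherd-Barron \cite{SB}. For the second difficulty we adjoin the infinitesimal motions of the cusps to the logarithmic tangent sheaf. Each of them raises the Euler characteristic by one, and Bogomolov's inequality, in the form given by Langer \cite{Lan}, allows only about $\frac83g$ of them.

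\vspace{0.2cm}

The paper has five sections.

Section \ref{SecFol} contains the facts about foliations that we need, and a first reduction which makes the logarithmic volume linear in $g$.

In Section \ref{SecSurf} we give the curve a small weight and continue the reduction. The resulting surface is described in Proposition \ref{PropChoice}.

Section \ref{SecCusps} bounds the number of independent motions of the cusps.

In Section \ref{SecModuli} we combine these results to bound the transcendence degree of a field of definition of $C$. This already settles the case of very general curves.

Section \ref{SecGeneral} passes to general curves by a boundedness argument.

\section{Foliations and Volumes}\label{SecFol}

All surfaces are projective. Betti numbers and the Euler number $e$ are $\ell$-adic. An \emph{snc} divisor $A$ is reduced, with smooth components and normal crossings. For a component $\Gamma$ we put $\beta(\Gamma):=\Gamma\cdot(A-\Gamma)$. If $A$ lies on the surface $X$, we put
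\[ \bar e(X,A):=e(X\setminus A)+\#\{\text{connected components of }A\}. \]
Divisors may have real coefficients, and $L\succeq L'$ means that $L-L'$ is pseudo-effective. On normal surfaces we use Mumford's intersection product, and we often suppress pull-backs under birational morphisms. The minimal model program for surfaces and the classification of dlt surface singularities hold in every characteristic, see \cite{Tan} and \cite[Sections 2.2 and 3.3]{Kol}.

Let $\Lambda$ be nef and big. The Hodge index theorem gives
\begin{equation}\label{EqHodge} \vol(L)\leq \max(0,L\cdot\Lambda)^2/\Lambda^2. \end{equation}
It also shows that a divisor $L$ with $L^2>0$ and $L\cdot\Lambda>0$ is big and satisfies $L\cdot\Lambda'\geq(L^2\Lambda'^2)^{1/2}$ for all nef $\Lambda'$.

For a power $q$ of $p$ let $F_q$ be the corresponding power of the absolute Frobenius. Let $\cW$ be a torsion-free sheaf of rank two on a smooth surface $S$, and take slopes with respect to a nef and big $\Q$-divisor $\Lambda$. We write
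\[ L_{\max}(\cW):=\sup_q\frac{\mu_{\max}(F_q^*\cW)}{q},\qquad \iota_\Lambda(\cW):=2L_{\max}(\cW)-c_1(\cW)\cdot\Lambda\geq0, \]
and $\Delta(\cW):=4c_2(\cW)-c_1(\cW)^2$. In rank two, \cite[Theorem 5.1]{Lan} says that
\begin{equation}\label{EqLanger} \Delta(\cW)\,\Lambda^2\geq-\iota_\Lambda(\cW)^2. \end{equation}

Now let $\cW=\Omega_S(\log B)$ with $B$ snc. For a saturated invertible subsheaf $\cO(M)$ we always write $Q:=K_S+B-M$. If $\cO(M)$ destabilizes $\cW$, then $\iota_\Lambda(\cW)=(M-Q)\cdot\Lambda$. On the other hand,
\begin{equation}\label{EqSemistable} \iota_\Lambda(\cW)\leq\tfrac14\max(0,(K_S+B)\cdot\Lambda)\qquad\text{if $\cW$ is semistable.} \end{equation}
Indeed, let $F_q^*\cW$ be the first unstable pull-back, with graded pieces of classes $L_1$ and $L_2$. By Cartier descent the canonical connection does not preserve the destabilizing subsheaf. This gives a non-zero map $\cO(L_1-L_2)\to\Omega_S\subseteq\cW$, hence $q\,\iota_\Lambda(\cW)\leq\frac12(K_S+B)\cdot\Lambda$.

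The next lemma transfers these inequalities to singular models. The modification along the negative part used in its proof is an idea of Miyaoka \cite{Miy}. We carry it out on Frobenius pull-backs.

\begin{lem}\label{LemModel}
Let $A$ be an snc divisor on a smooth surface $X$, and let $\varphi:X\to Y$ be a composition of birational steps of the $(K_X+A)$-minimal model program. Let $S\to Y$ be the minimal resolution, $T$ its exceptional locus, and $B$ the push-forward of $A$ to $S$. Let $G$ be the pull-back of $K_Y+\varphi_*A$ to $S$, and put $N_0:=K_S+B-G$. Let $s$ be the number of connected components of $B$, let $\nu$ be the number of curves contracted by $\varphi$ that are not in $A$, and put $e_0:=e(S\setminus B)+s/2$.
\begin{enumerate}
\item[(a)] The divisor $B$ is snc and $0\leq N_0\leq T\leq B$. The curves in $T$ are smooth and rational. A connected component of $T$ is either a \emph{twig}, that is, a chain $T_1,\dots,T_r$ with $\beta(T_1)=1$ and $\beta(T_i)=2$ for $i>1$, or it is \emph{isolated}, that is, a connected component of $B$. An isolated component is a tree with $\beta\leq3$, and $\beta=3$ occurs in it at most once.
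\item[(b)] We have $\bar e(S,B)=\bar e(X,A)-\nu$, so $e_0=\bar e(X,A)-\nu-s/2$.
\item[(c)] Let $\pi:\tS\to S$ be a birational morphism from a smooth surface. Let $\cO(qM')\subseteq F_q^*\pi^*\Omega_S(\log B)$ be a saturated invertible subsheaf, and put $Q':=K_S+B-M'$. Then there is a divisor $\xi$ on $\tS$ with $\xi^2\geq G^2-4e_0$ such that
\[ M'-\tfrac12(G+\xi)\qquad\text{and}\qquad Q'-\tfrac12(G-\xi) \]
are effective and supported on $\pi^{-1}(T)$.
\item[(d)] If $\Lambda$ is a nef and big $\Q$-divisor pulled back from $Y$, then
\[ (G^2-4e_0)\,\Lambda^2\leq\iota_\Lambda(\Omega_S(\log B))^2. \]
\end{enumerate}
\end{lem}

\begin{proof}
(a) The pair $(Y,\varphi_*A)$ is dlt. As $S$ is minimal, a curve in $T$ has a non-negative coefficient in $G-K_S$. This coefficient is strictly smaller than its coefficient in $A$, since the curve is contracted by the program. So the curve lies in $A$, and $0\leq N_0\leq T$. The remaining statements are the classification of dlt singularities with reduced boundary.

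(b) Contracting a curve of the boundary does not change $\bar e$. In particular, $\bar e(S,B)=\bar e(Y,\varphi_*A)$. Suppose that a step contracts a curve $\Gamma$ that is not in the current boundary $A'$. Then $\Gamma\cong\PP^1$ and $(K+A'+\Gamma)\cdot\Gamma<0$. Every point of $\Gamma\cap A'$ has coefficient at least $1$ in the different, so there is at most one such point. Hence the step lowers $\bar e$ by one.

(c), (d) Write $N_0=N^{\rm tw}+N^{\rm is}$ for the parts on the twigs and on the isolated components. Let $N'$ be the part on one isolated component $T'$. Since $K_S$ is non-negative on the curves of $T$, we have
\[ -N'^2=-N'\cdot(K_S+B)\leq-N'\cdot T'=-(K_S+T')\cdot T'=2. \]
So $(N^{\rm is})^2\geq-2s$.

On a twig the residue sequences split. Hence $\Omega_S(\log B)$ restricts to $\cO\oplus\cO(-1)$ on $T_1$ and to $\cO^2$ on the other $T_i$. Starting at $T_1$ we can glue trivial line subbundles along the chain. The quotient is a line bundle $\cL$ on the union of the twigs that has the same degree as $K_S+B$ on every component. Put
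\[ \cW_q:=\ker\bigl(F_q^*\Omega_S(\log B)\longrightarrow F_q^*\cL|_{\lfloor qN^{\rm tw}\rfloor}\bigr). \]
This is a vector bundle with $c_1(\cW_q)=q(K_S+B)-\lfloor qN^{\rm tw}\rfloor$. By the condition on the degrees, $c_2(\cW_q)=q^2e(S\setminus B)$. Therefore
\[ \lim_{q\to\infty}q^{-2}\Delta(\cW_q)=4e(S\setminus B)-G^2-(N^{\rm is})^2\leq4e_0-G^2. \]
In (d) the divisor $\Lambda$ is trivial on $T$, so $\iota_\Lambda(\cW_q)=q\,\iota_\Lambda(\Omega_S(\log B))$. Thus (d) follows from \eqref{EqLanger}.

For (c), pull the subsheaf back to larger $q$ and intersect it with $\pi^*\cW_q$. We get a saturated subsheaf of class $q(M'-N_1)$ with quotient of class $q(Q'-N_2)$, where $N_1,N_2\geq0$ and $q(N_1+N_2)=\pi^*\lfloor qN^{\rm tw}\rfloor$. The product of the two classes is at most $c_2(\cW_q)$. In the limit along a subsequence we have $N_1+N_2=N^{\rm tw}$ and $(M'-N_1)\cdot(Q'-N_2)\leq e(S\setminus B)$. Subtract $\frac12N^{\rm is}$ from both factors. Their sum becomes $G$, and their product increases by $-\frac14(N^{\rm is})^2\leq s/2$. Their difference is the required $\xi$.
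\end{proof}

The following notion records the topology of a resolved cuspidal curve.

\begin{definition}\label{DefConfig}
A \emph{configuration} of type $(g,b)$ consists of a smooth surface $X$ with $b_1(X)=0$ and an snc divisor $E+C$ on it with the following properties. The curve $C$ is irreducible of genus $g\geq2$. The divisor $E$ is a negative definite forest of $b_2(X)-b$ rational curves. Every connected component of $E$ meets $C$ at most once. For $0<t\leq1$ we put $v_t:=\vol(K_X+E+tC)$.
\end{definition}

A direct count gives
\begin{equation}\label{EqEuler} \bar e(X,E)=b+2,\qquad\bar e(X,E+C)=2g+b+1. \end{equation}
Blowing up a point and adding the exceptional curve to $E$ gives a configuration of the same type.

A \emph{foliation} $\cF$ is a line in the space of rational vector fields. So it is defined on every birational model, and it has a canonical divisor $K_\cF$ on every normal one. On a smooth surface with an snc divisor $B$, foliations correspond to saturated invertible subsheaves $\cO(M)\subseteq\Omega_S(\log B)$, and $Q$ is the sum of $K_\cF$ and the non-invariant components of $B$. The $p$-th power map on $\cO(-Q)\subseteq T_S(-\log B)$ defines a section of $\cO(pQ-M)$, the \emph{$p$-curvature}. It vanishes along every invariant curve that is not in $B$.

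If the $p$-curvature is zero, $\cF$ is called \emph{$p$-closed}. Then every normal model $Y$ has a quotient $\varpi:Y\to Y/\cF$, which is finite and purely inseparable of degree $p$. We have $\varpi^*K_{Y/\cF}=K_Y+(p-1)K_\cF$. For a curve $\Gamma$, the pull-back of $\varpi(\Gamma)$ is $\Gamma$ if $\Gamma$ is invariant and $p\Gamma$ otherwise (see \cite{Eke}).

For a foliation on a configuration we put
\[ Q_t:=K_\cF+(\text{non-invariant part of }E+tC), \]
and we use the same symbol for its push-forwards.

\begin{lem}\label{LemQuotient}
Let $\cF$ be a foliation on a configuration $(X,E,C)$.
\begin{enumerate}
\item[(a)] If $\cF$ is not $p$-closed, then $(p+1)Q_t\succeq K_X+E+tC$.
\item[(b)] If $\cF$ is $p$-closed, then a resolution of $X/\cF$ carries a configuration $(X',E',C')$ of the same type, where $C'$ is $C$ or its Frobenius twist. For every birational morphism $\varphi:X\to Y$ to a normal surface, the push-forward of $K_{X'}+E'+tC'$ to $Y/\cF$ pulls back to
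\[ L:=K_Y+\varphi_*(E+tC)+(p-1)Q_t. \]
In particular, $p\,v'_t\leq\vol(L)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Take $B=E$. The $p$-curvature shows $(p+1)Q\succeq K_X+E$, and even $(p+1)Q\succeq K_X+E+C$ if $C$ is invariant.

(b) Let $Z\subseteq X/\cF$ be a finite set outside of which $X/\cF$ is smooth and the image of $E+C$ is snc. Take a log resolution $X'$ that is an isomorphism exactly over the complement of $Z$. Let $E'$ be the preimage of $\varpi(E)\cup Z$, and let $C'$ be the strict transform of $\varpi(C)$. Then $E'$ is negative definite, and $b_1(X')=0$ because $X$ dominates $X'$. The map $\varpi$ is a universal homeomorphism and the resolution has connected fibres. So every connected component of $E'$ meets $C'$ at most once, and $\bar e(X',E')=\bar e(X,E)$.

After blowing up points over $Z$, the map $X\dashrightarrow X'$ becomes a morphism with connected fibres. The preimage of $E'$ is a forest of rational curves, hence so is $E'$. By \eqref{EqEuler} the type is unchanged. The formula for $L$ follows from the formulas for $\varpi^*$. Finally, the volume does not decrease under birational push-forward, and $\varpi^*$ multiplies it by $p$.
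\end{proof}

We call $(X',E',C')$ the \emph{quotient configuration}. A configuration obtained by finitely many such steps is said to be \emph{derived} from $(X,E,C)$.

\begin{prop}\label{PropDescent}
From every configuration of type $(g,b)$ one can derive a configuration with $v_1\leq V:=2(p+1)(2g+b+1)$.
\end{prop}

\begin{proof}
Suppose that $v:=v_1>V$. Apply Lemma \ref{LemModel} to $A=E+C$ and the minimal model $Y$. Then $G$ is nef, $G^2=v$, and $4e_0<2v/(p+1)$ by \eqref{EqEuler}. Part (d) gives
\[ \iota_G(\Omega_S(\log B))>\frac{p-1}{p+1}\,v\geq\frac v3. \]
By \eqref{EqSemistable} the bundle is unstable, and the destabilizing foliation satisfies $Q_1\cdot G<v/(p+1)$. It is $p$-closed by Lemma \ref{LemQuotient}(a). By \eqref{EqHodge} the quotient configuration has
\[ v_1'\leq\frac1p\Bigl(1+\frac{p-1}{p+1}\Bigr)^2v\leq\frac89v. \]
So we are done after finitely many steps.
\end{proof}

\section{Choice of the Ambient Surface}\label{SecSurf}

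The surface in Proposition \ref{PropDescent} may still have about as many moduli as the curve. To improve on this, we study $v_t$ for small $t$.

\begin{lem}\label{LemPseff}
Let $(X,E,C)$ be a configuration and $0<\tau\leq1$. If the gonality of $C$ is at least $3/\tau$, then $K_X+\tau C\succeq0$.
\end{lem}

\begin{proof}
By adjunction the $(K_X+\tau C)$-minimal model program does not contract $C$. So it contracts only $(-1)$-curves. If the claim fails, it ends with $\PP^2$ and $\deg C<3/\tau$, or with a $\PP^1$-bundle on whose fibres $C$ has degree less than $2/\tau$. The base of this bundle is $\PP^1$ because $b_1(X)=0$. Both cases contradict the assumption.
\end{proof}

In this section and the next one we assume that \emph{$C$ has gonality greater than $g/4$, that $t\in(0,\frac12]$ is rational, and that $g$ is large in terms of $t$ and $b$}. The symbol $O(x)$ stands for a quantity that is bounded above by $x$ times a constant depending only on $p$. In particular, the constant does not depend on $t$.

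Run the $(K_X+E+tC)$-minimal model program $\varphi:X\to Y$. It does not contract $C$, so all its steps are $(K_X+E)$-negative. We use the notation of Lemma \ref{LemModel} for $A=E$ and call $(S,B)$ the \emph{$t$-model}. The image of $C$ on $S$, which may be singular, is again denoted by $C$. Let $\bC$ be the pull-back to $S$ of the image of $C$ on $Y$, and put
\[ P:=G+t\bC,\qquad H:=G+\bC,\qquad v:=P^2=v_t,\qquad w:=P\cdot H=v+(1-t)P\cdot C. \]
Then $P$ is nef and $P=K_S+B+tC-N$ with $0\leq N\leq N_0$. Adjunction gives $H\cdot C\geq2g-2$. Since $H=P+(1-t)\bC$, the divisor $H$ is nef and $H^2\geq g-1$. Lemma \ref{LemPseff} with $\tau=t^2$ shows
\begin{equation}\label{EqPseff} G+t^2\bC\succeq0,\qquad 2P\succeq t\bC,\qquad 2P\succeq tH,\qquad P\cdot B\leq v. \end{equation}

If $\bC^2<0$, then $P\cdot C\geq H\cdot C$. Otherwise $\bC$ is nef, and we intersect it with $(1+t)P=tH+(G+t^2\bC)$. In both cases we get
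\begin{equation}\label{EqLower} P\cdot C\geq t(g-1),\qquad w\geq v\geq\tfrac12t^2(g-1). \end{equation}
So for large $g$ every constant depending on $t$ and $b$ is $O(v)$. From $(1-t)\bC^2=H\cdot C-P\cdot C$ we get $\bC^2\geq-2P\cdot C$, hence $G^2\geq v-3tP\cdot C$. As $e_0\leq b+2$, this gives
\begin{equation}\label{EqG} G^2\geq-5v,\qquad G^2-4e_0\geq v-7tw. \end{equation}
Finally we put $\alpha:=(7tw/H^2)^{1/2}$. By \eqref{EqPseff} we have $H^2\leq2w/t$ and $G+2t^2H\succeq0$, so
\begin{equation}\label{EqAlpha} t\leq\alpha\leq\bigl(7tw/(g-1)\bigr)^{1/2},\qquad G+\alpha H\succeq0. \end{equation}

We first show that the size of $(S,B)$ is controlled by $v$. Write $\cT_S:=T_S(-\log B)$.

\begin{lem}\label{LemSize}
The following hold on the $t$-model.
\begin{enumerate}
\item[(a)] Every invertible subsheaf $\cO(M)\subseteq\Omega_S(\log B)$ satisfies $M\cdot P\leq2v$.
\item[(b)] The numbers $s$, $\nu$, $-N_0^2$ and $-K_S\cdot C$ are $O(v)$.
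\item[(c)] All points of $C$ have multiplicity at most $2/t$. The number of points of multiplicity greater than $1/t$ is $O(v)$.
\item[(d)] We have $h^1(\cO_S)=O(v)$ and $h^1(\cT_S)=O(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We may assume that the subsheaf is saturated. If the foliation is not $p$-closed, then $Q_t\cdot P>0$ by Lemma \ref{LemQuotient}. If it is $p$-closed, then $P+(p-1)Q_t$ is big on $Y$, because \eqref{EqLower} applies to the quotient configuration. In both cases $Q_t\cdot P\geq-v$. Hence $M\cdot P\leq v-Q_t\cdot P\leq2v$.

(b) By (a) and $G\cdot P\geq-v$ we have $\iota_P(\Omega_S(\log B))\leq5v$. Lemma \ref{LemModel}(d) and \eqref{EqG} give $-e_0=O(v)$, and then Lemma \ref{LemModel}(b) bounds $s$ and $\nu$. We have $N_0\cdot B\leq N_0\cdot(K_S+B)=N_0^2$ and $G\cdot B\leq P\cdot B\leq v$. Therefore
\begin{equation}\label{EqKB} -2s\leq(K_S+B)\cdot B\leq v+N_0^2, \end{equation}
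which bounds $-N_0^2$. The Hodge index theorem and \eqref{EqPseff} give $C^2\leq4v/t^2$. If $C^2<0$, then $K_S\cdot C>0$. Otherwise $C$ is nef, and $K_S+t^2C\succeq0$ gives $-K_S\cdot C\leq4v$.

(c) The first claim holds because $(S,B-N+tC)$ is log canonical and $B-N\geq0$. The latter also gives
\begin{equation}\label{EqKC} 0\leq(K_S+C)\cdot C\leq P\cdot C+(1-t)C^2\leq6v/t^2. \end{equation}
A point of multiplicity $m>1/t$ contributes at least $m(m-1)\geq1/(2t^2)$ to $(K_S+C)\cdot C$.

(d) We claim that $h^0(L)=O(v)$ for every line bundle with $L\cdot P=O(v)$. Let $L_0$ be the moving part of $|L|$. If it maps $S$ onto a surface, then $h^0(L)\leq L_0^2+2\leq(L\cdot P)^2/v+2$. If it maps $S$ onto a curve, then $b_1(S)=0$ implies $L_0\equiv d\Gamma$, where $d\geq h^0(L)-1$ and $\Gamma$ moves in a linear pencil without fixed components. Either $C$ lies in a member of the pencil, or $\Gamma\cdot C>g/4$. By \eqref{EqLower} and \eqref{EqPseff}, respectively, we get $\Gamma\cdot P\geq1$. So $d=O(v)$, and the claim is proved.

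Since $b_1(S)=0$, we have $h^1(\cO_S)\leq h^0(K_S)=O(v)$ (see \cite[Lecture 27]{Mum}). Next let $\cW$ be $\cT_S$ or $\cT_S^\vee\otimes K_S$. Each is a twist of $\Omega_S(\log B)$ by a line bundle of $P$-degree $O(v)$. If $\cW$ has a non-zero section, then its saturation has non-negative degree, and this degree is $O(v)$ by (a). So the quotient has degree $O(v)$ as well, and the claim gives $h^0(\cW)=O(v)$. This bounds $h^0(\cT_S)$ and $h^2(\cT_S)$. By Riemann--Roch,
\[ -\chi(\cT_S)=e(S\setminus B)-2\chi(\cO_S)-G^2-N_0^2+\tfrac12(K_S+B)\cdot B, \]
and this is $O(v)$ by \eqref{EqG}, \eqref{EqKB} and (b).
\end{proof}

We call the $t$-model \emph{semistable} or \emph{unstable} if $\Omega_S(\log B)$ has this property with respect to $H$.

\begin{lem}\label{LemStep}
If the $t$-model is semistable, then $v\leq14tw$. If it is unstable, with destabilizing subsheaf $\cO(M)$ and corresponding foliation $\cF$, then the following hold.
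\begin{enumerate}
\item[(a)] We have $M+\alpha H\succeq0$.
\item[(b)] If $v>3(p+1)\alpha w$, then $\cF$ is $p$-closed.
\item[(c)] If $\cF$ is $p$-closed, then the $t$-model of the quotient configuration satisfies
\[ v'\leq\frac vp+O(\alpha w),\qquad
w'\leq\begin{cases}\frac34w+O(\alpha w)&\text{if $C$ is invariant,}\\ 3pw+O(\alpha w)&\text{otherwise.}\end{cases} \]
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $v>14tw$. Then $G^2-4e_0>v/2$ by \eqref{EqG}. Lemma \ref{LemModel}(d) and \eqref{EqSemistable} show that $\Omega_S(\log B)$ is unstable with respect to $P$. Lemma \ref{LemModel}(c) attaches to the destabilizing subsheaf a divisor $\xi$ with $\xi^2>0$ and $\xi\cdot P>0$. Hence $\xi\cdot H>0$, and the $t$-model is unstable. This proves the first assertion.

Now let $\xi$ be attached to $\cO(M)$, so that $\xi\cdot H>0$. Put $\zeta:=\xi+\alpha H$. By \eqref{EqG} we have $\zeta^2\geq v$. So $\zeta$ is big and $\zeta\cdot P\geq v$. Since $2M\geq G+\zeta-\alpha H$, part (a) follows from \eqref{EqAlpha}. Moreover,
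\[ Q\cdot P=\tfrac12(G-\zeta+\alpha H)\cdot P\leq\tfrac12\alpha w,\qquad Q\cdot H\leq\tfrac12G\cdot H\leq\tfrac12w. \]
We also have $tC\cdot P\leq2tw\leq2\alpha w$ and $tC\cdot H\leq2w$. Hence $Q_t\cdot P\leq3\alpha w$ and $Q_t\cdot H\leq3w$, and $Q_t\cdot H\leq w/2$ if $C$ is invariant. Part (b) now follows from Lemma \ref{LemQuotient}(a).

For (c) consider the big divisor $L=P+(p-1)Q_t$ on $Y$, and put $u:=L\cdot P>0$. Applying \eqref{EqHodge} with $\Lambda=P$ and with $\Lambda=P+\alpha H$ gives
\[ pv'\leq\frac{u^2}v,\qquad pv'\leq\frac{(v+6p\alpha w)^2}{v+2\alpha w}\leq v+18p^2\alpha w. \]
So $pv'\leq\min(u,v)+O(\alpha w)$, which includes the first inequality.

The nef divisor $P'$ on $X'$ is at most the pull-back of its push-forward to $Y/\cF$, and the difference is exceptional. This push-forward is obtained from that of $K_{X'}+E'+tC'$ by subtracting an effective divisor that does not contain the image of $C$. Lemma \ref{LemQuotient}(b) and the projection formula therefore give $P'\cdot C'\leq\delta\,L\cdot\bC$, where $\delta=1/p$ if $C$ is invariant and $\delta=1$ otherwise. As $(1-t)L\cdot\bC=L\cdot H-u$, we get
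\[ w'\leq u/p+O(\alpha w)+\delta(L\cdot H-u)\leq\delta L\cdot H+O(\alpha w). \]
It remains to note that $L\cdot H\leq3pw$, and that $L\cdot H\leq\frac{p+1}2w$ if $C$ is invariant.
\end{proof}

\begin{lem}\label{LemHalving}
The invariants $v'$, $w'$ of the $\frac t2$-model satisfy
\[ v'\leq v,\qquad w'\leq w-\tfrac t2\bigl(1-\tfrac t2\bigr)\bC^2. \]
\end{lem}

\begin{proof}
Let $P'$ be the nef part of $K_X+E+\frac t2C$. Then $\varphi_*P'$ is nef, and it is obtained from $P-\frac t2\bC$ by subtracting an effective divisor that does not contain $C$. Hence $v'\leq(\varphi_*P')^2\leq\varphi_*P'\cdot P\leq v-\frac t2P\cdot C$ and $P'\cdot C\leq P\cdot C-\frac t2\bC^2$. Insert both into $w'=v'+(1-\frac t2)P'\cdot C$.
\end{proof}

We can now choose the surface on which the moduli will be counted.

\begin{prop}\label{PropChoice}
For $0<\varepsilon<1$ there is a finite set $I\subseteq(0,\frac12]\cap\Q$, depending only on $p$ and $\varepsilon$, with the following property. Let $g$ be large in terms of $p$, $b$ and $\varepsilon$. From every configuration of type $(g,b)$ whose curve has gonality greater than $g/4$ one can derive a configuration whose $t$-model, for some $t\in I$, satisfies:
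\begin{enumerate}
\item[(a)] The numbers $v$, $\alpha H^2$ and $tw\log_2(4/t)$ are at most $\varepsilon g$.
\item[(b)] If the model is unstable and $C$ is invariant under the destabilizing foliation, then this foliation is not $p$-closed.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{PropDescent} we may assume that $v_1\leq6(p+1)g$. Let $P_1$ be the nef part of $K_X+E+C$. The negative part does not contain $C$, so $P_1\geq P+(1-t)C$ on $X$. Hence $v\leq w\leq P\cdot P_1\leq6(p+1)g$ for every $t$.

Choose $l$ with $(\frac34)^l\,6(p+1)\leq\varepsilon$, and put $\kappa:=(4p)^l\,6(p+1)$ and $\eta:=\varepsilon^2/(21\kappa)$. If $w\leq\kappa g$, then $\alpha\leq(14t\kappa)^{1/2}$. So there is a rational number $t_0\leq\min(\frac12,\eta/\kappa)$ such that the following holds whenever $t\leq t_0$ and $w\leq\kappa g$. The numbers $14tw$, $3(p+1)\alpha w$ and $tw\log_2(4/t)$ are at most $\varepsilon g$, and the bounds in Lemma \ref{LemStep}(c) imply
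\[ v'\leq\tfrac12v+\tfrac14\varepsilon g,\qquad w'\leq4pw,\qquad w'\leq\tfrac78w\ \text{ if $C$ is invariant}. \]
Put $t_j:=2^{-j}t_0$ and $I:=\{t_j\mid0\leq j\leq4\kappa/\eta+1\}$. For $t_j\in I$, call a derived configuration \emph{$j$-admissible} if its $t_j$-model satisfies
\[ v\leq\varepsilon g,\qquad w\leq(\kappa-j\eta/4)g. \]

There is a $0$-admissible configuration. Indeed, as long as $v>\varepsilon g$ and $w\leq\kappa g$, Lemma \ref{LemStep} shows that the $t_0$-model is unstable with a $p$-closed foliation. The quotient has $v'\leq\frac34v$ and $w'\leq4pw$. So at most $l$ steps are needed.

Since $w>0$, admissibility forces $j<4\kappa/\eta$. Take the largest $j$ that occurs, and put $t:=t_j$. By \eqref{EqLower} the infimum of $w$ over the $j$-admissible configurations is positive. Choose one for which $w$ is less than $\frac87$ times this infimum. Then (b) holds, since otherwise the quotient would be $j$-admissible with $w'\leq\frac78w$.

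By Lemma \ref{LemHalving} and the maximality of $j$ we have $t\bC^2\leq\eta g$. Hence $H^2\leq2w+\eta g/t$, and
\[ (\alpha H^2)^2=7tw\,H^2\leq7\kappa(2t\kappa+\eta)g^2\leq\varepsilon^2g^2.\qedhere \]
\end{proof}

\section{Moving Cusps}\label{SecCusps}

We keep the notation of the previous section. Let $\pi:\tS\to S$ be the minimal sequence of blow-ups after which the reduced total transform $D$ of $B+C$ is snc. As $B$ is snc, every centre lies on the strict transform of $C$. For $x\in S$ let $E_x$ be the reduced exceptional divisor over $x$.

A singular point of $C\subseteq S$ is called \emph{good} if it does not lie on $B$, has one branch, and has multiplicity at most $1/t$. The other singular points and the points of $B\cap C$ are called \emph{bad}. Let $n$ be the total number of branches of $C$ at bad points.

The first-order deformations of $(\tS,D)$ are governed by $\cT:=T_{\tS}(-\log D)$, which sits in an exact sequence
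\begin{equation}\label{EqSequence} 0\longrightarrow\cT\longrightarrow\pi^*\cT_S\longrightarrow\cR\longrightarrow0. \end{equation}
Let $\cR_0\subseteq\cR$ be the subsheaf of sections supported on the exceptional locus. The goal of this section is to bound
\[ h:=h^0(\cR_0), \]
the number of independent motions of the singular points. Let $f$ be the map from the smooth curve $C\subseteq\tS$ to $S$. Let $R$ be the degree of the zero divisor of
\[ df:T_C(-f^{-1}(B)_{\rm red})\longrightarrow f^*\cT_S. \]

\begin{lem}\label{LemTorsion}
We have $h\leq R+n$. The sheaf $\cR/\cR_0$ is a line bundle on $C\subseteq\tS$ of degree at most $2g-2-K_S\cdot C-R$.
\end{lem}

\begin{proof}
The restriction $\cR|_C$ is the quotient of $f^*\cT_S$ by $T_C(-(D-C)|_C)$, and $\cR/\cR_0$ is $\cR|_C$ modulo torsion. Its degree is
\[ -(K_S+B)\cdot C+2g-2+\#f^{-1}(B)-R, \]
which gives the second claim. The length of the torsion of $\cR|_C$ is $R$ plus the number of branches at singular points outside $B$.

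We show that $H^0(\cR)\to H^0(\cR|_C)$ is injective. Represent a section $\sigma$ by local sections $\theta$ of $\pi^*\cT_S$. Let $x$ be the first centre, and put $J:=\mathfrak m_x\cO_{\tS}$. Choose local coordinates at $x$ that include equations for the branches of $B$, and let $y$ run over the remaining coordinates. Sections of $\cT$ map $y$ into $J$. So the functions $\theta(y)$ glue to a constant
\[ c_y\in H^0(\cO_{\tS}/J)=k. \]
Let $S_1$ be the blow-up of $x$, and let $B_1$ be the union of the exceptional curve and the strict transform of $B$. A computation in coordinates shows that the $\theta$ lie in the pull-back of $T_{S_1}(-\log B_1)$ if and only if all $c_y$ vanish. If $\sigma|_C=0$, then $\theta(y)$ vanishes at the points of $C$ over $x$, so indeed $c_y=0$. We can now repeat the argument with $(S_1,B_1)$. In the end the $\theta$ are logarithmic along $D-C$ and tangent to $C$, so $\sigma=0$.

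Hence $H^0(\cR_0)$ embeds in the torsion of $\cR|_C$. Let $x$ be good, and let $z$ be a parameter of $C$ over $x$. Then $J\cO_C\subseteq(z^2)$, so $\theta(y)|_C\equiv c_y$ modulo $z^2$ for both coordinates. Thus $\theta|_C$ cannot vanish to order exactly one. The torsion at this point has length at least two, so the image of $H^0(\cR_0)$ in it is a proper subspace. This saves one dimension at each good point, and $h\leq R+n$ follows.
\end{proof}

This lemma is enough if there is a destabilizing foliation transversal to $C$.

\begin{prop}\label{PropTransversal}
Assume that the $t$-model is unstable and that $C$ is not invariant under the destabilizing foliation. Then $h\leq2g+2n+2\alpha H^2+4v$.
\end{prop}

\begin{proof}
The dual of $df$ is non-zero on $f^*\cO(M)$, so $M\cdot C\leq2g-2+n-R$. By \eqref{EqKC} we have $C^2\geq-2P\cdot C$ on $S$. Hence $C+2P$ is nef, and Lemma \ref{LemStep}(a) gives
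\[ M\cdot(C+2P)\geq-\alpha(H\cdot C+2w)\geq-2\alpha H^2. \]
Now use $M\cdot P\leq2v$ and Lemma \ref{LemTorsion}.
\end{proof}

The semistable case needs a local estimate. A centre of $\pi$ is called \emph{free} if it lies on exactly one exceptional curve, and \emph{satellite} if it lies on two. A \emph{tip} of $E_x$ is a component with $\beta=1$ in $D$. Let $\omega_x$ be the number of satellite centres over $x$, let $\tau_x$ be the number of tips, and let $r_x$ be the number of branches of $B+C$ at $x$.

Consider the blow-ups along a single branch of $C$, and count the leaves of the exceptional tree other than the most recent curve. One such leaf appears at the second blow-up. After that a new leaf can appear only at the start of a run of satellite centres. These runs correspond to the characteristic pairs of the branch, so a branch of multiplicity $m$ has at most $\log_2m$ of them (see \cite{Cam}). Every tip arises in this way from some branch. By Lemma \ref{LemSize}(c) we obtain
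\begin{equation}\label{EqTips} \sum_{x\text{ bad}}\tau_x\leq n\log_2(4/t). \end{equation}

\begin{lem}\label{LemLocal}
Let $Z$ be an effective integral divisor supported on $E_x$, and put
\[ \gamma(Z):=-Z^2+2Z\cdot(2K_{\tS}+D). \]
Then $\gamma(Z)\geq-1-r_x-\tau_x$. If $x$ is good, then $\gamma(Z)+\omega_x-1\geq-2$, and equality implies $\chi(\cO_Z)\geq2$.
\end{lem}

\begin{proof}
Write $Z=\sum c_iE_i^*$, where the $E_i^*$ are the total transforms of the exceptional curves. At the $i$-th centre, let $m_i$ be the multiplicity of the strict transform of $B+C$, and let $\mu_i$ be that of the reduced total transform. Then
\[ \gamma(Z)=\sum c_i(c_i+2\mu_i-6),\qquad\chi(\cO_Z)=\sum\tfrac12c_i(c_i+1). \]
A term of $\gamma(Z)$ is non-negative if $\mu_i=3$. If $\mu_i=2$, it is at least $-1$, with equality only for $c_i=1$. A centre with $m_i=1$ has $\mu_i=3$ unless it is free. In that case a smooth branch is tangent to an exceptional curve, and its later centres are satellite. So the centres with $m_i=1$ contribute at least $-r_x$.

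Suppose that $m_1=2$. Then the later centres with $m_i=2$ are free and have $\mu_i=3$. Hence $\gamma(Z)\geq-1-r_x$. If $x$ is good, then $\omega_x\geq1$, and $\gamma(Z)=-2$ requires $c_i=1$ for two indices. This proves the lemma for $m_1=2$.

Now suppose that $m_1\geq3$. Blow up only the centres with $m_i\geq2$, and let $K$, $D$, $Z$ and $\beta$ refer to the resulting surface. An exceptional curve $U$ with $U^2=-a$ has $(2K+D)\cdot U=a+\beta(U)-4$. Consider the maximal chains $U_1,\dots,U_r$ of exceptional $(-2)$-curves with $\beta(U_1)=1$ and $\beta(U_i)=2$ for $i>1$. Let $j$ be their number. Let $W$ be the sum over all these chains of $\sum_i\frac{r+1-i}{r+1}U_i$. Each chain contributes $-\frac r{r+1}$ to $W^2$.

We claim that $2K+D-W$ is non-negative on all exceptional curves. It is zero on the chains. On any other curve $U$, with $d$ chains attached, its degree is at least $a+\beta(U)-4-d/2$.
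\begin{itemize}
\item Let $a\geq2$. The path from $U$ to a $(-1)$-curve avoids the chains, so $d\leq\beta(U)-1$. This suffices if $\beta(U)\geq3$, or if $\beta(U)=2$ and $d=0$. In the remaining cases $a\geq3$ by the maximality of the chains.
\item Let $a=1$. Then $\beta(U)=m+d'$, where $m\geq2$ is the multiplicity at the centre of $U$, and $d'\in\{d,\dots,2\}$ is the number of exceptional neighbours. The bound is non-negative unless $m=2$ and $d=d'\leq1$. But then the exceptional divisor is a chain ending in $U$ that meets the strict transform only in $U$. This would give $m_1=2$.
\end{itemize}
By the claim, the centres with $m_i\geq2$ contribute an integer which is at least $-Z^2+2Z\cdot W\geq W^2$. So they contribute at least $\min(0,1-j)$, and
\[ \gamma(Z)\geq\min(0,1-j)-r_x. \]
We have $j\leq\tau_x$. If $x$ is good, then the last centre over $x$ is a satellite centre with $m_i=1$. The count of leaves preceding the lemma therefore gives $j\leq\omega_x$, hence $\gamma(Z)\geq-\omega_x$.
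\end{proof}

Next we construct the polarization for Bogomolov's inequality. Let $E_{\rm good}$ be the sum of the $E_x$ over all good points, and put $D_0:=D-E_{\rm good}$.

\begin{lem}\label{LemPolarization}
The divisor $K_{\tS}+D_0$ is big. Its nef part $\Pi$ differs from $H$ by a divisor that is contracted in $Y$, and
\[ g-1\leq\Pi^2\leq(K_{\tS}+D)^2-\sum_{x\text{\rm\ good}}(\omega_x-1)+\sum_{x\text{\rm\ bad}}\tau_x+O(v). \]
If the $t$-model is semistable, then $L_{\max}(\pi^*\cT_S)\leq\alpha H^2$ with respect to $\Pi$.
\end{lem}

\begin{proof}
The pair $(S,B-N+tC)$ is log canonical, and it is canonical at the good points. Hence
\[ K_{\tS}+D_0=P+(1-t)C+\Theta, \]
where $\Theta$ is effective and contracted in $Y$, and $\pi_*\Theta=N$. So this divisor is big. Its negative part $N_1$ consists of rational curves, and therefore $N_1\leq\Theta$. In particular, $\Pi$ and $H$ have the same push-forward to $Y$.

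Over a good point, $K_{\tS}+D_0$ is a pull-back minus $\sum(m_i-1)E_i^*$. By the proximity inequalities it is non-negative on the curves of $E_x$, so $N_1$ has no component there. We claim that $N_1$ contains no $(-1)$-curve. Such a curve would lie over a bad point. By Lemma \ref{LemModel}(a), applied to the minimal model of $(\tS,D_0)$, the divisor $D_0$ would remain snc after its contraction. This contradicts the minimality of $\pi$. So $\tS$ is the minimal resolution of that minimal model, and the same lemma gives $N_1\leq D_0-C$. It follows that $\Pi\cdot C\geq2g-2$ and $\Pi^2\geq(1-t)\Pi\cdot C\geq g-1$.

If $a_\Gamma$ denotes the coefficient of $\Gamma$ in $N_1$, then $-N_1^2=\sum a_\Gamma(2-\beta(\Gamma))$. The curves over bad points contribute at most $\sum\tau_x$. The other curves come from $T$, and their coefficients are at most those in $N_0$. By Lemma \ref{LemModel}(a) they contribute at most $-N_0^2+s=O(v)$. For a good point we have $(K_{\tS}+D)\cdot E_x=-1$ and $E_x^2=-1-\omega_x$. So removing $E_x$ from $D$ lowers $(K_{\tS}+D)^2$ by $\omega_x-1$. Together this gives the upper bound for $\Pi^2=(K_{\tS}+D_0)^2-N_1^2$.

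Now assume semistability. By \eqref{EqAlpha} we have $G\cdot H\geq-\alpha H^2$. So the slope of $\pi^*\cT_S$ is at most $-\frac12G\cdot H\leq\alpha H^2$. A saturated invertible subsheaf of $F_q^*\pi^*\cT_S$ has class $-qQ'$, with $Q'$ and $\xi$ as in Lemma \ref{LemModel}(c). By \eqref{EqSemistable},
\[ y:=\xi\cdot H\leq\tfrac14\max(0,G\cdot H). \]
Write $\xi=\bar\xi+\xi'$ and $\Pi=H+\Pi'$, where $\bar\xi$ is pulled back from $Y$, and $\xi'$ and $\Pi'$ are contracted in $Y$. Then $-\Pi'^2\leq H^2$, and $-\xi'^2=\bar\xi^2-\xi^2\leq y^2/H^2+7tw$ by \eqref{EqG}. The Cauchy--Schwarz inequality gives
\[ \xi\cdot\Pi\leq y+(y^2+7twH^2)^{1/2}\leq\max(0,G\cdot H)+\alpha H^2. \]
Hence $-Q'\cdot\Pi\leq\frac12(\xi\cdot\Pi-G\cdot H)\leq\alpha H^2$.
\end{proof}

We come to the main estimate of this section.

\begin{prop}\label{PropSemistable}
If the $t$-model is semistable and $\alpha H^2\leq g$, then
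\[ h\leq\tfrac83g+O\bigl(\alpha H^2+v+n\log_2(4/t)\bigr). \]
\end{prop}

\begin{proof}
Let $\cQ\subseteq\cR_0$ be the subsheaf generated by the global sections, and let $\cV\subseteq\pi^*\cT_S$ be its preimage. So $\cV$ is torsion-free of rank two and $\cV/\cT=\cQ$. Let $\cQ_x$ be the part of $\cQ$ over $x$, and put $h_x:=h^0(\cQ_x)$. Let $Z_x$ be the effective cycle $c_1(\cQ_x)$, and put $Z:=\sum Z_x$. Since $\cQ_x$ is globally generated and $R^1\pi_*\cO_{\tS}=0$, we have $\chi(\cQ_x)=h_x$. Hence $\chi(\cV)=\chi(\cT)+h$. By Riemann--Roch this means
\begin{equation}\label{EqDelta} \Delta(\cV)=4e(\tS\setminus D)-(K_{\tS}+D)^2-4h-\sum_x\gamma(Z_x). \end{equation}

Let $E'$ be the sum of the components of $E_{\rm good}$ that do not occur in $Z$. At their generic points $\cV$ equals $\cT$, and over a good point $\cT\subseteq\mathfrak m_x\cdot\pi^*\cT_S$. So $\cV(E')$ is contained in $\pi^*\cT_S$. Since $Z+2E'\geq E_{\rm good}$, Lemma \ref{LemPolarization} gives
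\[ \iota_\Pi(\cV)\leq2\alpha H^2+(K_{\tS}+D-Z-2E')\cdot\Pi\leq2\alpha H^2+\Pi^2. \]
As $\Pi^2\geq g-1$ and $\alpha H^2\leq g$, inequality \eqref{EqLanger} yields $\Delta(\cV)\geq-\Pi^2-O(\alpha H^2)$. We insert this into \eqref{EqDelta} and use the upper bound for $\Pi^2$. For the bad points we apply Lemma \ref{LemLocal} and \eqref{EqTips}. The result is
\[ 4h\leq4e(\tS\setminus D)-\sum_{x\text{ good}}\bigl(\gamma(Z_x)+\omega_x-1\bigr)+O\bigl(\alpha H^2+v+n\log_2(4/t)\bigr). \]

We claim that $\gamma(Z_x)+\omega_x-1\geq-h_x$ for every good point. If $h_x=0$, then $Z_x=0$ and the claim is clear. If $h_x=1$, then $\cQ_x$ is the structure sheaf of a subscheme with divisorial part $Z_x$. So $\chi(\cO_{Z_x})\leq1$, and Lemma \ref{LemLocal} applies. For $h_x\geq2$ it applies directly. Finally,
\[ e(\tS\setminus D)=e(S\setminus B)-e(C\setminus B)\leq b+2g+n. \]
Thus $4h\leq8g+h+O(\alpha H^2+v+n\log_2(4/t))$.
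\end{proof}

\section{The Number of Moduli}\label{SecModuli}

Fix an algebraically closed subfield $k_0\subseteq k$. For a curve $C$ over $k$, let $\md(C)$ be the smallest transcendence degree over $k_0$ of an algebraically closed subfield over which $C$ is defined. This is the dimension of the closure of its moduli point in $M_{g,k_0}$. It does not change under Frobenius twists. We bound it by tangent spaces using the following standard fact.

\begin{lem}\label{LemStack}
Let $\mathfrak M$ be a quasi-separated algebraic stack locally of finite type over $k_0$. If the space of first-order deformations of $x\in\mathfrak M(k)$ has dimension $d$, then $x$ is defined over an algebraically closed subfield of transcendence degree at most $d$ over $k_0$.
\end{lem}

\begin{proof}
We may replace $\mathfrak M$ by the reduced closure of $x$. After shrinking, it is then a gerbe over a smooth variety $U$, and $x$ maps to the generic point (see \cite[Tag 06RC]{Sta}). A gerbe is smooth over its base, so $\dim U\leq d$. It has an object over the algebraic closure of $k_0(U)$ in $k$, and this object becomes isomorphic to $x$ over $k$.
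\end{proof}

We apply this to polarized surfaces with an snc divisor. It shows that a pair $(X,A)$ is defined over a field of transcendence degree at most
\begin{equation}\label{EqPair} h^1(T_X(-\log A))+h^1(\cO_X). \end{equation}

\begin{lem}\label{LemUnits}
If $C$ carries a non-constant rational function with $d$ distinct zeros and poles, then $\md(C)\leq2g-2+d$.
\end{lem}

\begin{proof}
After extracting $p$-th roots we may assume that the function $u$ is separable. Let $Z$ be the set of its zeros and poles. Consider the stack of pointed curves together with a function that has prescribed orders at the points and no other zeros or poles. The first-order deformations of $(C,Z,u)$ are the sections of the cokernel of $du/u:T_C(-Z)\to\cO_C$. This cokernel has length $2g-2+d$.
\end{proof}

In particular, a curve with $\md(C)>\frac52g$ has gonality greater than $g/4$, so Sections \ref{SecSurf} and \ref{SecCusps} apply to it. The passage from $X$ to $S$ may contract curves outside $E$, so $C\subseteq S$ need not be cuspidal. The next lemma shows that it nearly is.

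\begin{lem}\label{LemBad}
If $\md(C)>\frac52g$ and $g$ is large in terms of $t$ and $b$, then $n=O(v)$.
\end{lem}

\begin{proof}
Let $\Phi_x\subseteq X$ be the fibre over $x\in S$. Call $x$ \emph{special} if $\Phi_x$ contains a curve that is not in $E$. There are at most $\nu$ special points. Call a connected component of $E$ \emph{surviving} if it is not contracted to a point of $S$. As $B$ is snc, each $\Phi_x$ meets at most two surviving components, and it meets two only if $x$ is special. So there are at most $s+\nu$ surviving components.

Over a non-special point of $B\cap C$, the curve $C\subseteq X$ meets a surviving component, and it meets each of them at most once. Hence $B\cap C$ has at most $s+2\nu$ points. By Lemma \ref{LemSize} there are $O(v)$ bad points, each with at most $2/t$ branches. It therefore suffices to show that at most $3b$ points have more than one branch.

Such a point $x$ is special. Take the sum of the curves in $\Phi_x$ that are not in $E$, and add the $\Q$-divisor supported on $E$ that makes it orthogonal to all curves of $E$. Call the result $L_x$. As $E$ is negative definite, $L_x$ is effective. Its support is the union of $\Phi_x$ and the surviving components that meet $\Phi_x$. So the support of $L_x|_C$ consists of the points of $C$ over $x$ and at most two further points.

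Suppose that there are more than $3b$ such points. Then we can choose $x_0,\dots,x_b$ among them such that the support of each $L_{x_i}|_C$ contains a point that is not in the earlier supports. So these divisors on $C$ are linearly independent. But the orthogonal complement of $E$ in the N\'eron--Severi group has rank at most $b$, and $b_1(X)=0$. Hence a non-trivial integral combination of the $L_{x_i}$ is principal. Restricting to $C$, we get a non-constant function with at most $(b+1)(2/t+2)$ zeros and poles. For large $g$ this contradicts Lemma \ref{LemUnits}.
\end{proof}

\begin{thm}\label{ThmModuli}
Let $\varepsilon>0$. If $g$ is large in terms of $p$, $b$ and $\varepsilon$, then the curve of every configuration of type $(g,b)$ satisfies $\md(C)\leq(\frac83+\varepsilon)g$.
\end{thm}

\begin{proof}
It suffices to prove $\md(C)\leq\frac83g+O(\varepsilon g)$ for $\varepsilon<1$. We may assume that $\md(C)>\frac52g$. Pass to the $t$-model given by Proposition \ref{PropChoice}. By Lemma \ref{LemBad} we have $n=O(v)$.

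Suppose first that the model is unstable and that $C$ is invariant under the destabilizing foliation. By \eqref{EqPair} and Lemma \ref{LemSize}(d), the pair $(S,B)$ is defined over an algebraically closed field $k_1$ of transcendence degree $O(v)$. The numerical class of $H$ is defined over $k_1$. By uniqueness, so is the destabilizing subsheaf, and hence so is its $p$-curvature. The latter is non-zero by Proposition \ref{PropChoice}(b), and it vanishes along $C$. So $C$ is defined over $k_1$, and $\md(C)=O(\varepsilon g)$.

In the other cases we have
\[ h\leq\tfrac83g+O(\varepsilon g). \]
For an unstable model this follows from Proposition \ref{PropTransversal}. For a semistable model it follows from Proposition \ref{PropSemistable}, because then $v\leq14tw$ by Lemma \ref{LemStep}, so that $n\log_2(4/t)=O(\varepsilon g)$.

By Lemmas \ref{LemTorsion} and \ref{LemSize}(b), the line bundle $\cR/\cR_0$ has degree at most $2g-h+O(v)$. The theorems of Clifford and Riemann--Roch give
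\[ h^0(\cR/\cR_0)\leq\max(0,g-h/2)+O(v). \]
Now apply \eqref{EqPair} to $(\tS,D)$. Using \eqref{EqSequence} and Lemma \ref{LemSize}(d), we conclude that
\begin{align*}
\md(C)&\leq h^1(\cT)+h^1(\cO_{\tS})\leq h^0(\cR)+h^1(\cT_S)+h^1(\cO_S)\\
&\leq\max(h,g+h/2)+O(v)\leq\tfrac83g+O(\varepsilon g).\qedhere
\end{align*}
\end{proof}

\section{General Curves}\label{SecGeneral}

Theorem \ref{ThmModuli} leaves open the possibility that the curves in question form a dense countable union of small subvarieties of $M_g$. To exclude this we use Proposition \ref{PropDescent} once more, together with a case of Alexeev's boundedness theorem as stated in \cite[Theorem 1]{HK}: for every $d>0$ there is an $r$ such that $r(K_Y+C)$ is very ample for all log canonical surface pairs $(Y,C)$ over an algebraically closed field for which $C$ is reduced and $K_Y+C$ is ample of volume $d$. The degree estimate in the next proof follows a method from \cite{HMX}.

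\begin{lem}\label{LemBounded}
Fix $g$ and $b$, and consider the configurations $(X,E,C)$ of type $(g,b)$ with $v_1\leq V$ whose curve has gonality at least $6$. Each of them admits a birational morphism $X\to Y$ to a normal surface, not contracting $C$, such that $Y$ and the image of $E+C$ belong to a bounded family.
\end{lem}

\begin{proof}
By Lemma \ref{LemPseff} we have $K_X+\frac12C\succeq0$. Contract $(-1)$-curves $\Gamma$ with $\Gamma\cdot C\leq1$ as long as possible. Then $C$ stays smooth, $K+C$ becomes nef, and $(K+C)^2\geq\frac12(K+C)\cdot C>0$. The curves orthogonal to $K+C$ are $(-2)$-curves disjoint from $C$. Contracting them gives a log canonical pair $(Y,C)$ on which $H:=K_Y+C$ is ample and Cartier. On $X$ we have $H\leq K_X+C$, so $H^2$ is an integer between $1$ and $V$. Hence a fixed multiple of $H$ is very ample, and it remains to bound $H\cdot E$.

Let $P'$ be the nef part of $K_X+E+C+2H$. It is computed by a minimal model program whose steps are $(K_X+E+C)$-negative. By adjunction, a curve contracted in such a step has degree at least $-2$ with respect to the log canonical divisor. So its $H$-degree is less than $1$. By induction on the steps, this degree is an integer, hence zero, and $H$ descends numerically. Thus $H$ is orthogonal to the negative part. Since $3H\leq P'\leq3(K_X+E+C)$, we get
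\[ H\cdot E\leq H\cdot P'\leq\tfrac13P'^2\leq3V.\qedhere \]
\end{proof}

We can now prove the main result.

\begin{thm}\label{ThmMain}
Let $\Sigma$ be a smooth projective surface over $k$ with $b_1(\Sigma)=0$, and let $\varepsilon>0$. If $g$ is large in terms of $p$, $b_2(\Sigma)$ and $\varepsilon$, then the curves of genus $g$ that admit an injective morphism to $\Sigma$ lie in a closed subset of $M_g$ of dimension at most $(\frac83+\varepsilon)g$.
\end{thm}

\begin{proof}
Put $b:=b_2(\Sigma)$, and let $\mathcal C\subseteq M_g(k)$ be the set of curves that occur in a configuration of type $(g,b)$. Conjugating a configuration by a power of the Frobenius automorphism of $k$ changes neither its type nor $v_1$. So $\mathcal C$ is stable under Frobenius twists in both directions. By Proposition \ref{PropDescent}, every curve in $\mathcal C$ occurs in a configuration with $v_1\leq V$.

If $C\to\Sigma$ is injective, then the image is cuspidal, and $C$ is purely inseparable over its normalization. A log resolution of the image is therefore a configuration of type $(g,b)$ whose curve is a Frobenius twist of $C$. Hence $C\in\mathcal C$. It remains to bound the dimension of an irreducible component $W$ of the closure of $\mathcal C$.

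By Lemma \ref{LemUnits}, the curves of gonality less than $6$ form a constructible set of dimension at most $2g+8$. So we may assume that the curves of $\mathcal C\cap W$ of gonality at least $6$ are dense in $W$. Apply Lemma \ref{LemBounded} to them. By resolving geometric generic fibres and using Noetherian induction, we obtain finitely many smooth projective families $\mathcal X\to U$ over irreducible varieties. Each carries a relatively snc divisor $\mathcal B$ whose components have irreducible fibres, and one component is a distinguished family of curves of genus $g$. Every pair from Lemma \ref{LemBounded} has a log resolution among the fibres $(\mathcal X_u,\mathcal B_u)$, where $\mathcal B_u$ contains the exceptional curves and the strict transform of the image of $E+C$.

For one of these families the closure of the image of $U\to M_g$ contains $W$. Choose a point $u\in U(k)$ that comes from a configuration $(X,E,C)$. After blowing up $X$ we may assume that $X\to\mathcal X_u$ is a morphism. Then $E+C$ is contained in the union of the exceptional locus and the strict transform of $\mathcal B_u$.

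The first centre of $X\to\mathcal X_u$ lies in a unique locally closed stratum of $(\mathcal X,\mathcal B)$, and this stratum is smooth over $U$. Replace $U$ by an irreducible component of the stratum through the centre, blow up the tautological section, and add the exceptional divisor to $\mathcal B$. The new base dominates the old one. Repeating this for all centres, we extend $(X,E+C)$ to a smooth family with a relatively snc divisor.

Betti numbers, genera and intersection numbers are constant in this family. So its geometric generic fibre is a configuration of type $(g,b)$ over an extension field of $k$. Its curve has $\md\geq\dim W$ with respect to the subfield $k$. Theorem \ref{ThmModuli} now gives $\dim W\leq(\frac83+\varepsilon)g$.
\end{proof}

Taking $\Sigma=\PP^2$ and $\varepsilon=\frac16$, we obtain the answer to (Q1).

\begin{cor}\label{CorPlane}
For every prime $p$ there is a number $g_0$ such that a general curve of genus $g\geq g_0$ over $k$ admits no injective morphism to $\PP^2$. In particular, it is not birational to a cuspidal plane curve.
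\end{cor}

The points of an affine variety of dimension $d$ can always be separated by $2d+1$ regular functions. For $d=1$ we now see that this cannot be improved, even for smooth curves.

\begin{cor}\label{CorAffine}
Let $C$ be as in Corollary \ref{CorPlane}, and let $c\in C$ be any point. Then no two regular functions separate the points of $C\setminus\{c\}$.
\end{cor}

\begin{proof}
An injective morphism $C\setminus\{c\}\to\A^2$ has a pole at $c$. So its extension $C\to\PP^2$ sends $c$ to the line at infinity and is injective.
\end{proof}

We close with two examples that show the limits of Theorem \ref{ThmMain}.

\begin{example}
Every curve embeds in a rational surface, namely in a suitable blow-up of the plane containing a birational model. So the lower bound for $g$ has to depend on $b_2(\Sigma)$.\hfill$\triangleleft$
\end{example}

\begin{example}
The complement of a ramification point in a hyperelliptic curve of genus $g$ is a smooth affine plane curve $y^2+a(x)y=f(x)$. As in the proof of Corollary \ref{CorAffine}, every hyperelliptic curve therefore maps injectively to $\PP^2$ (see also \cite[Section 3]{BV}). These curves have $2g-1$ moduli. So the constant $\frac83$ cannot be replaced by a number smaller than $2$. We do not know whether it can be replaced by $2$.\hfill$\triangleleft$
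\end{example}

\end{document}
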